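\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\g}{\mathbf{g}}
\def\H{{\mathfrak H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{The Mass Equidistribution Conjecture for Miyawaki Lifts of Large Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
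\subjclass[2020]{11F46, 11F27, 58J51}
\begin{abstract}
We prove the mass equidistribution conjecture of Cogdell and Luo for the Miyawaki lifts of pairs of elliptic eigenforms, in every sufficiently large odd degree. The proof is unconditional. It follows that the zero divisors of these lifts equidistribute as the weight grows.
\end{abstract}
\maketitle

\section{Introduction}
Holowinsky and Soundararajan \cite{HS10} proved that the mass of an elliptic Hecke eigenform spreads evenly over the modular curve as the weight grows. Cogdell and Luo \cite{CL11} predicted the same behaviour in every degree and confirmed it on average. Let $S_\kappa^a$ be the space of Siegel cusp forms of weight $\kappa$ for $\Gamma_a=\Sp_a(\Z)\subset\GL_{2a}(\Z)$. For $0\ne\F\in S_\kappa^a$ let $\mu_\F$ be the probability measure on $\Gamma_a\backslash\H_a$ proportional to $|\F(X+iY)|^2\det Y^{\kappa-a-1}dX\,dY$. In the form given in \cite[Conjecture 1.1]{JLS24}, the prediction is:
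\begin{center}
along any sequence of Hecke eigenforms with $\kappa\to\infty$,\\
the measures $\mu_\F$ tend to the invariant probability measure.
\end{center}

J\"a\"asaari, Lester and Saha \cite{JLS24} proved this for Saito--Kurokawa lifts, assuming the Generalized Riemann Hypothesis. For Ikeda lifts there are results on special Eisenstein series as test functions \cite{Liu17}, \cite{KaKi22}. In odd degree $a>1$ we know of no sequence for which the conjecture has been established.

The natural candidates in odd degree are the lifts predicted by Miyawaki \cite{Mi92} and constructed by Ikeda \cite{Ik06}. Let $\kappa=k+n+1$ be even, and let $f\in S_{2k}^1$ and $g\in S_\kappa^1$ be Hecke eigenforms. Restrict the Ikeda lift of $f$ of degree $2n+2$ to $\H_{2n+1}\times\H_1$ and take the Petersson product with $g$. The result $\F_{f,g}\in S_\kappa^{2n+1}$ is a Hecke eigenform if it is not zero. We settle the conjecture for these forms when $n$ is large. The proof relies on results of Weil \cite{We65}, Ikeda \cite{Ik01}, Katsurada and Kawamura \cite{KK15}, Ito \cite{It23} and on \cite{HS10}.

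\medskip\noindent
{\bf Theorem} {\it There is an absolute constant $n_0$ with the following property. Fix $n\ge n_0$ and put $a=2n+1$. Let $(f,g)$ run through any sequence of pairs of Hecke eigenforms as above with $\kappa\to\infty$. Then $\F_{f,g}\neq0$ for large $\kappa$, and for every bounded continuous function $\varphi$ on $\Gamma_a\backslash\H_a$ we have
\begin{equation}
\int\varphi\,d\mu_{\F_{f,g}}\longrightarrow
\frac1{\operatorname{vol}(\Gamma_a\backslash\H_a)}\int_{\Gamma_a\backslash\H_a}\varphi\,\frac{dX\,dY}{\det Y^{a+1}}.
\end{equation}}

In addition, the zero divisors of $\F_{f,g}$, divided by $\kappa$, converge as currents to $-\frac i{2\pi}\partial\bar\partial\log\det Y$. The constant $n_0$ is effective but very large, so small degrees such as $3$ remain open.

There are three steps. We compute the integrals of $|\F_{f,g}|^2$ over large symplectic subgroups. We show that the Fourier coefficients of large rank of $|\F_{f,g}|^2$ tend to zero. Finally we prove that these two facts determine the limit measure.

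\section{Ikeda's lifts and Siegel's local densities}
Put $N=a+1$, $j=\lfloor N^{2/3}\rfloor$ and $\eta=1/(30\log N)$. We assume that $N$ exceeds a suitable absolute constant and that $k$ is large in terms of $N$. A symbol $O(\cdot)$ in an exponent has an absolute constant. Other implied constants, and small constants $\delta>0$, may depend on $N$ and on fixed compact sets. They are independent of $k,f,g$ unless we say otherwise.

Let $W_m$ be the standard symplectic space of dimension $2m$, with standard Lagrangian $\langle e_1,\dots,e_m\rangle$. Put $G_m=\Sp(W_m)$ and $G=G_N$. We give $[L]=L(\Q)\backslash L(\A)$ the invariant probability measure. We write $T[A]=A^tTA$, $\e(x)=e^{2\pi ix}$ and $\mathbf n(X)=\left(\begin{smallmatrix}1&X\\0&1\end{smallmatrix}\right)$.

A symmetric integral matrix is even if its diagonal is even. For an even $\T>0$ of size $N$, with determinant $D$ and elementary divisors $d_N\mid\dots\mid d_1$, put $\Delta(\T)=\prod_i d_i^{\,i}$. We use the following consequences of the formulas for local densities and of the mass formula \cite[Chapters 5, 6]{Ki93}. The $\GL_N(\Z_p)$-orbit of $\T$ has volume $\asymp|\Delta(\T)|_p$. The genus of $\T$ contains $\ll D^{(N+1)/2+\varepsilon}/\Delta(\T)$ classes. There are $\ll D^\varepsilon$ genera of determinant $D$.

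Let $\alpha_p$, with $|\alpha_p|=1$, be the Satake parameters of $f$. Let $\tilde f=\sum c_{\tilde f}(D)\e(D\tau)$ be a corresponding eigenform of weight $k+1/2$ in the plus space. In the Ikeda lift $F\in S_\kappa^N$ the coefficient of $\e(\frac12\tr\T Z)$ is
$$c_{\tilde f}(D_0)\,(D/D_0)^{k/2-1/4}\prod_p\widetilde F_p(\T/2,\alpha_p).$$
Here $(-1)^kD_0$ is the fundamental discriminant attached to $(-1)^kD$, and $\widetilde F_p$ is the normalized polynomial part of the Siegel series \cite{Ik01}.

We view $F$ as a function on $[G]$ and scale it to norm $1$. For positive matrices of size $m$ let
$$w(T,Y)=\gamma_{m,\kappa}^{-1}\det Y^\kappa\det T^{\kappa-(m+1)/2}e^{-2\pi\tr TY},$$
where $\gamma_{m,\kappa}$ makes $w$ a probability density in $T$. For $Y$ in a compact set, Stirling's formula gives
\begin{equation}\label{W}
w(T,Y)\ll\kappa^{-m(m+1)/4}e^{-\delta\min(r^2/\kappa,\,r)},\qquad r=\|T-\kappa Y^{-1}/2\pi\|.
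\end{equation}
At the standard element of $G(\R)$ above $X+iY$ the value of $F$ is
$$\sum_\T c(\T)\,w(\T,Y)^{1/2}\,\e(\tfrac12\tr\T X).$$
The basic fact is that \emph{$c(\T)$ depends only on the genus of $\T$}.

By \cite{KK15}, the Petersson norm square of the unscaled lift is
$$\asymp\langle\tilde f,\tilde f\rangle\,2^{-(N-3)k}\,\Gamma_\C(\kappa)\prod_{1\le i<N/2}\Gamma_\C(2k+2i),$$
where $\Gamma_\C(s)=2(2\pi)^{-s}\Gamma(s)$; the $L$-values in their formula lie in the range of absolute convergence. By the duplication formula this is $\asymp\gamma_{N,\kappa}\langle\tilde f,\tilde f\rangle(4\pi)^k/\Gamma(k+\frac12)$. Hecke's argument gives $|c_{\tilde f}(D_0)|^2\Gamma(k-\frac12)(4\pi D_0)^{1/2-k}\ll D_0\langle\tilde f,\tilde f\rangle$. Hence
\begin{equation}\label{hecke}
|c(\T)|^2\ll\kappa D\prod_p|\widetilde F_p(\T/2,\alpha_p)|^2.
\end{equation}

Let $R$ denote right translation. We have $\langle R(h)F,F\rangle=B(h_\infty)\phi(h_{\rm fin})$. Here $B$ is the lowest weight matrix coefficient of the holomorphic discrete series, so $|B(h)|=\prod_i(\cosh t_i)^{-\kappa}$ if $h$ has singular values $e^{\pm t_i}$. The function $\phi=\prod\phi_p$ is the spherical function of the unitary degenerate principal series with Satake parameters $\alpha_pp^{(N+1)/2-i}$, $1\le i\le N$.

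If $h$ lies in the $G(\widehat\Z)$-double coset of $\diag(n_1,\dots,n_N,n_1^{-1},\dots,n_N^{-1})$ with positive integers $n_i$, put $\den h=\prod n_i$. Macdonald's formula \cite{Ma71} implies
\begin{equation}\label{mac}
|\phi(h)|\ll(\den h)^{b-N/2}\quad\text{if at most $b$ of the $n_i$ differ from $1$.}
\end{equation}
A double coset in $G_b$ has degree $\ll(\den h)^{2b+\varepsilon}$.

Let $\mathrm m_p$ be the probability measure on even $p$-adic matrices $\T$ whose Fourier transform, for the pairing $\frac12\tr\T X$, is $\phi_p(\mathbf n(X))$. It is $\GL_N(\Z_p)$-invariant. On the big cell the spherical vector is the square integrable function $(\den\mathbf n(X))^{-s}$ with $p^{-s}=\alpha_pp^{-(N+1)/2}$. Its Fourier transform is the Siegel series. At this $s$ the elementary factor of the Siegel series is $\asymp1$. Therefore $\mathrm m_p$ has density $\asymp|\widetilde F_p(\T/2,\alpha_p)|^2$.

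\begin{lemma}\label{local}
For $1\le e\le N/8$ and $r\ge0$ we have $\mathrm m_p\{p^r\mid d_{8e}\}\ll p^{-4re^2}$. Moreover
$$|c(\T)|^2\ll\kappa D^2\Delta(\T)^{1-\eta}.$$
\end{lemma}
\begin{proof}
Let $\mathcal L$ be the set of $\T$ whose upper right $e\times(N-e)$ block is divisible by $p^r$. Then $\mathrm m_p(\mathcal L)$ is the mean of $\phi_p(\mathbf n(X))$ over $X=p^{-r}\left(\begin{smallmatrix}0&X_2\\X_2^t&0\end{smallmatrix}\right)$, with $X_2$ modulo $p^r$. We have $\den\mathbf n(X)=(p^{re}/|\ker X_2|)^2$, the kernel being taken in $(\Z/p^r)^e$. A subgroup $C$ lies in this kernel with probability $|C|^{e-N}$. So \eqref{mac} gives
$$\mathrm m_p(\mathcal L)\ll p^{-re(N-4e)}\sum_C|C|^{-3e}\ll p^{-re(N-4e)}.$$
Suppose $p^r\mid d_{8e}$. The first $e$ columns of a random $A\in\GL_N(\Z_p)$ lie in the kernel of $\T$ modulo $p^r$ with probability $\gg p^{-re(N-8e)}$, and then $\T[A]\in\mathcal L$. This proves the first claim.

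Put $\lambda_i=\operatorname{ord}_pd_i$. Then
$$\sum_ii\lambda_i\le7\sum_i\lambda_i+120\sum_ee\lambda_{8e}\le7\sum_i\lambda_i+120\log N\,\max_ee^2\lambda_{8e}.$$
Thus the orbit of $\T$ has $\mathrm m_p$-measure $\ll|\Delta/D^7|_p^\eta$. Dividing by its volume gives $|\widetilde F_p|^2\ll|D^{7\eta}\Delta^{1-\eta}|_p^{-1}$. Since $\widetilde F_p=1$ for $p\nmid D$, the second claim follows from \eqref{hecke}.
\end{proof}

Consequently the very degenerate matrices carry little mass.

\begin{lemma}\label{rare}
Let $\Y\ge\lambda1_N>0$ and $\det\Y\ll1$. Then
$$\sum_{\Delta(\T)\ge\Delta_0}|c(\T)|^2\det(\T\Y)^Ne^{-\tr\T\Y}\ll
\kappa\Big(\frac{\det\Y}{\lambda^N}\Big)^{N/2}\det\Y^{-\frac{N+1}2-4}\,\Delta_0^{-\eta}.$$
\end{lemma}
\begin{proof}
By reduction theory, $\ll(\lambda^{-N}\det\Y)^{N/2}$ elements of $\GL_N(\Z)$ move $\Y$ by a bounded distance. Compare the sum over one class with an integral over $\SL_N(\R)$. It is at most a constant times this number times $|c(\T)|^2\exp(-\delta(D\det\Y)^{1/N})$. By Lemma \ref{local}, the sum of $|c(\T)|^2$ over the classes of determinant $D$ with $\Delta\ge\Delta_0$ is $\ll\kappa D^{(N+1)/2+2+\varepsilon}\Delta_0^{-\eta}$. Now sum over $D$.
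\end{proof}

\section{Symplectic periods and Weil's formula}
Let $N=m+b$ with $1\le b\le N^{3/4}$, and consider $G_m\times G_b\subset G$. We shall integrate a product of two translates of $F$ over $[G_m]$. Until the end of the proof of Theorem \ref{period}, the form $F$ and elements $x_1,x_2\in G(\R)$ are fixed, and implied constants may depend on them.

Let $U$ be the unipotent radical of the parabolic subgroup with Levi factor $\GL_m\times G_b$. Its center is $Z=\Sym_m$, and $U/Z=\Q^m\otimes W_b$. Let $F_T$ be the Fourier coefficient of $F$ along $Z$ for the character $\e(\frac12\tr TX)$. It vanishes unless $T>0$, and $\sum_T|F_T|^2\le\|F\|_\infty^2$. We regard $t>0$ as a scalar in $\GL_m(\R)$.

\begin{lemma}\label{horo}
Let $(G',U')$ be $(G,U)$ or $(G_m,Z)$. Let $\Psi$ be a smooth function on $[G']$, invariant under an open subgroup $K'\subset G'(\widehat\Z)$, whose derivatives up to order $\dim G$ are $O(1)$. Then
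$$\int_{[U']}\Psi(uAt)\,du\longrightarrow\int_{[G']}\Psi\qquad(t\to0),$$
uniformly for $A$ in a compact subset of $\SL_m(\R)$. If $K'$ contains $G'(\Z_2)$ or $G'(\Z_3)$, the error is $\ll[G'(\widehat\Z):K']^{1/2}\,t^{m/3}$.
\end{lemma}
\begin{proof}
Subtract the mean of $\Psi$ and choose $p$ with $G'(\Z_p)\subset K'$. Up to a bounded factor $t=p^{-r}$. By left invariance we may replace $t$ by the scalar $h=p^r\in\GL_m(\Q_p)$, at the cost of translating $\Psi$ by an element of $G'(\widehat\Z)$. By the Iwahori factorization, the $U'(\Z_p)$-average of $R(h)\Psi$ is its average over a fixed parahoric subgroup.

The functions of mean zero contain no $G'(\Q_p)$-invariant vector. The uniform bound for matrix coefficients \cite{Ho82}, \cite{Oh02} then gives a factor $p^{-r/2+\varepsilon r}$ for each of the $m$ long roots involved. So the averaged function and its derivatives have $L^2$-norm $\ll t^{m/3}$. Sobolev's inequality on the cover of level $K'$ completes the proof.
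\end{proof}

Put $l=4b+4$, and let $d(T)$ be the $(2l+4)$-th smallest elementary divisor of $T$.

\begin{lemma}\label{tail}
Let $q$ be a prime power, let $t\le1$, and let $A$ lie in a compact subset of $\SL_m(\R)$. Then $\sum_{q\mid d(T)}|F_T(uAtx_2)|^2$ is $\ll q^{-2}$ at $u=1$, and also on average over $u\in U(\Z)\backslash U(\R)$.
\end{lemma}
\begin{proof}
Put $\epsilon_q(T)=\prod_{i=1}^m\gcd(q,d_i(T))/q$. Let $S(t)$ be the sum $\sum_T\epsilon_q(T)|F_T(uAtx_2)|^2$, taken at $u=1$ or averaged. If $q\mid d(T)$, then $\epsilon_q(T)\ge q^{-2l-4}$. So it suffices to prove $S(t)\ll q^{-m/4}$.

First let $t\ge q^{-10}$. We need only consider $T$ with $\epsilon_q(T)>q^{-m/4}$. Such a $T$ has at least $m/2$ elementary divisors whose gcd with $q$ is at least $q^{1/2}$. Any $\T$ with upper left block $T$ has at least $m/2-b$ of them, so $\Delta(\T)\ge q^{N^2/20}$. For bounded $u$, the imaginary part $\Y$ of $uAtx_2(i1_N)$ satisfies $\Y\gg t^2$ and $\det\Y\asymp t^{2m}$. Apply Cauchy's inequality to the $O(Nb)$ entries of $\T$ outside $T$, and then Lemma \ref{rare}. These $T$ contribute $\ll t^{-O(Nb)}q^{-\eta N^2/20}\le q^{-N}$.

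Now let $t<q^{-10}$. The number $\epsilon_q(T)$ is the mean of $\e(\frac12\tr TX)$ over $X=(vw^t+wv^t)/q$ with $v,w\in(\Z/q)^m$. Thus $S(t)$ is a mean of integrals as in Lemma \ref{horo}, of products of two translates of $F$. Since $\den\mathbf n(X)\le q^2$, the index is $\ll q^{4N+2}$. Therefore $S(t)-S(q^{-10})\ll q^{2N+1-10m/3}\le q^{-N}$.
\end{proof}

Let $\ell$ be a rational Lagrangian subspace of $W_b\oplus W_b^-$, where $W_b^-$ carries the opposite form. Using exponential coordinates on $U$, put
$$I_\ell(T;x,x')=\int_{[\Q^m\otimes\ell]}F_T(ux)\,\overline{F_T(u'x')}\,d(u,u').$$
The function $u\mapsto F_T(ux)$ on $U(\A)$ is the theta function of a Schwartz function $\varphi_x$ on $(\A^m)^b$. The value $\varphi_x(0)$ is the sum over $S$ of the adelic Fourier coefficients of $F$ at $T\oplus S$. By genus invariance these are left invariant under $\SO(T)(\A)$. Applying this to all Heisenberg translates of $x$ shows that $\varphi_{hx}$ is the translate of $\varphi_x$ by $h\in\SO(T)(\A)$.

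We can therefore apply the Siegel--Weil formula \cite{We65} for the pair $O(T)\times\Sp(W_b\oplus W_b^-)$. For $m>4b+2$ it expresses the mean of a theta function over the orthogonal group as the absolutely convergent sum of its constant terms along all rational Lagrangians. In this range $O(T)$ and $\SO(T)$ give the same mean. Hence
\begin{equation}\label{SW}
\int_{[\SO(T)]}F_T(hx)\overline{F_T(hx')}\,dh=\sum_\ell I_\ell(T;x,x').
\end{equation}

For large $P$ let $\mathcal G_P$ be the set of even $T>0$ such that no prime power $q>P$ divides $d(T)$. It is a union of genera. Integrals in $A$ are taken over $\SL_m(\Z)\backslash\SL_m(\R)$, with total mass $1$.

\begin{lemma}\label{dom}
For fixed $P$ there are numbers $M_\ell$ with $\sum_\ell M_\ell<\infty$ such that for all $t$
$$\int\sum_{T\in\mathcal G_P}|I_\ell(T;Atx_1,Atx_2)|\,dA\le M_\ell.$$
\end{lemma}
\begin{proof}
Let $y_i\in G_b(\R)$ be the component of $x_i$ in an Iwasawa decomposition for our parabolic subgroup. By holomorphy,
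$$|I_\ell(T;Ay_1,Ay_2)|=\det A^{2\kappa}e^{-2\pi\tr T[A]}\,\mathcal J_\ell(T)\qquad(A\in\GL_m(\R)),$$
and $\mathcal J_\ell(T)$ is a genus invariant. The archimedean factor of $I_\ell$ is the value at $0$ of a Gaussian. The $U$-components of the $x_i$ translate this Gaussian, which can only decrease the absolute value. So
$$|I_\ell(T;Atx_1,Atx_2)|\ll t^{2m\kappa}e^{-\delta t^2\tr T[A]}\mathcal J_\ell(T).$$
After unfolding and summing dyadically, it is enough to find a summable family $M'_\ell$ with
\begin{equation}\label{dyadic}
\sum_{T\in\mathcal G_P/\SL_m(\Z),\ X\le\det T<2X}\mathcal J_\ell(T)\ll M'_\ell X^\kappa.
\end{equation}

Fix an even $T_1>0$ of size $l$. The Fourier--Jacobi coefficient of $F$ of index $T_1$ has a finite theta decomposition. Its components $\tilde F_i$ are cusp forms of degree $N-l$ and weight $\kappa-l/2$. Let $T$ have upper left block $T_1$ and Schur complement $S$. Then $F_T$ is a sum of boundedly many products of a theta function of $T_1$ and a coefficient $(\tilde F_i)_S$. The integral $I_\ell$ factors along the rational splitting $T\cong T_1\oplus S$. We obtain
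$$\mathcal J_\ell(T)\le M'_\ell\sum_{i,i'}\tilde{\mathcal J}^{i,i'}_\ell(S),$$
where $\tilde{\mathcal J}^{i,i'}_\ell$ is formed from $\tilde F_i,\tilde F_{i'}$. The $M'_\ell$ are sums of absolute values of terms of finitely many Siegel Eisenstein series of degree $2b$ and weight $l/2>2b+1$. They are summable.

The $\tilde F_i$ are bounded on the group. By Parseval's identity,
$$\sum_S\tilde{\mathcal J}^{i,i'}_\ell(S)\det A'^{\,2\kappa-l}e^{-2\pi\tr S[A']}\ll1,$$
uniformly in $\ell$ and $A'\in\GL_{m-l}(\R)$. Combine the last two inequalities and integrate over $\det A'^{\,2}=1/X$ modulo $\SL_{m-l}(\Z)$. This gives
$$\sum_{T/\SL_m(\Z),\ X\le\det T<2X}r^*(T,T_1)\,\mathcal J_\ell(T)\ll M'_\ell X^{\kappa-l/2},$$
where $r^*$ counts primitive representations. By Siegel's formula the genus mean of $r^*(T,T_1)$ is $\asymp\det T^{-l/2}\prod_p\delta_p^*(T,T_1)$, with the primitive local densities $\delta_p^*$.

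So \eqref{dyadic} follows if we find finitely many $T_1$ such that $\max_{T_1}\prod_p\delta_p^*(T,T_1)\gg1$ on $\mathcal G_P$. For $p>P$ the rank of $T$ modulo $p$ is at least $2l+4$. Counting vectors one at a time in a unimodular summand gives $\delta_p^*\ge1-O(p^{-2})$ for every $T_1$. For $p\le P$ the condition on $T$ defines a compact set of $p$-adic matrices. Each of them represents some nondegenerate matrix of size $l$ primitively, and $\delta_p^*(T,T_1)$ is locally constant for nondegenerate $T_1$. Compactness and the Chinese remainder theorem give the required finite set.
\end{proof}

\begin{lemma}\label{deg}
If $\ell$ is not the graph of an element of $G_b(\Q)$, then for each $A$ we have $\sum_T|I_\ell(T;Atx_1,Atx_2)|\to0$ as $t\to0$.
\end{lemma}
\begin{proof}
The space $\ell$ meets $W_b\oplus0$. After translating $x_1$ by $\Gamma_b$ we may assume $(e_N,0)\in\ell$. The first projection of $\ell$ then lies in $e_N^\perp$. In the first factor of $I_\ell$ we may replace $F$ by its mean $F^\circ$ over $[\Q^m\otimes e_N]$. This is the part of the Fourier series with $\T_{iN}=0$ for $i\le m$. It suffices to show that $F^\circ(uAtx_1)\to0$ uniformly for $u\in Z(\R)\exp(\R^m\otimes e_N^\perp)$.

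Expand according to $\T_{NN}=2r$. The element $uAt$ commutes with the corresponding root group, so the $r$-th term is $O(r^{-2})$ uniformly. For fixed $r$ use the theta decomposition of the Jacobi cusp form of index $r$. Let $Y'$ be the upper left block of size $N-1$ of the imaginary part of our point. The $r$-th term is
$$\ll_r\det Y'^{\,1/4}\sup_{z\in\R^{N-1}}\sum_{v\in0\oplus\Z^{b-1}}e^{-\pi Y'[v+z]/2r}.$$
The lower right block of size $b-1$ of $Y'$ is independent of $u$ and $t$, while $\det Y'\asymp t^{2m}$. The claim follows.
\end{proof}

\begin{theorem}\label{period}
Let $N=m+b$ with $1\le b\le N^{3/4}$. For $x_1,x_2\in G(\R)$ we have
$$\int_{[G_m]}F(xx_1)\overline{F(xx_2)}\,dx=\sum_{\gamma\in G_b(\Q)}\phi(\gamma)\,B(x_2^{-1}\gamma x_1).$$
\end{theorem}
\begin{proof}
Since $\mathcal G_P$ is a union of genera, \eqref{SW} and Lemma \ref{dom} give
$$\int\sum_{T\in\mathcal G_P}F_T(Atx_1)\overline{F_T(Atx_2)}\,dA=\sum_\ell\int\sum_{T\in\mathcal G_P}I_\ell(T;Atx_1,Atx_2)\,dA.$$
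We let $t\to0$. All integrands are bounded by $\|F\|_\infty^2$, and by Lemma \ref{dom} we may pass to the limit term by term. By Lemma \ref{deg} only the graphs $\ell=\{(\gamma^{-1}w,w)\}$ survive. For these
$$I_\ell=\int_{[U]}F_T(uAt\gamma x_1)\overline{F_T(uAtx_2)}\,du.$$

Let $E_P=\prod_pE_{P,p}$ be the spectral projection of $Z(\A_{\rm fin})$ given by the congruence conditions that define $\mathcal G_P$. A finite partial product sends $F$ to a finite combination of translates, to which Lemma \ref{horo} applies. Lemma \ref{tail} controls the remaining primes. Hence
\begin{equation}\label{EP}
\big\langle E_PR(x_1)F,R(x_2)F\big\rangle_{[G_m]}=\sum_\gamma\langle R(\gamma_{\rm fin})E_PF,F\rangle\,B(x_2^{-1}\gamma x_1).
\end{equation}
By Lemma \ref{tail} the left side and each term on the right tend to the desired limits as $P\to\infty$. The sum of $|B|$ over a $\Gamma_b$-double coset is $\ll$ its degree. So it remains to prove, uniformly in $P$,
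\begin{equation}\label{unif}
\langle R(\gamma_{\rm fin})E_PF,F\rangle\ll(\den\gamma)^{-5b+\varepsilon}.
\end{equation}

This is a local question. Let $\gamma$ be diagonal with entries $n_i^{\pm1}$, $1\le i\le b$, where the $n_i$ are powers of $p$. Decompose the spherical vector under $Z(\Q_p)$ as $\int v_T$. The measure $\|v_T\|^2dT$ is the image of $\mathrm m_p$ under $\T\mapsto T$. By the Stone--von Neumann theorem the fibre at $T$ is the Weil representation tensored with a unitary representation. In the Weil representation the $U(\Z_p)$-fixed vectors are the functions on $(T^{-1}\Z_p^m/\Z_p^m)^b$, and $\gamma$ acts by dilations. Therefore
$$|\langle\gamma v_T,v_T\rangle|\le\prod_i\epsilon_{n_i}(T)^{1/2}\,\|v_T\|^2.$$
Let $e=\lfloor N/16\rfloor$ and $r=\operatorname{ord}_pd_{8e}(\T)$. Then $T$ has at least $N/2-2b\ge10b$ elementary divisors of valuation at most $r$. So the product is at most $p^{5b^2r}(\den\gamma)^{-5b}$. By Lemma \ref{local} the $\mathrm m_p$-mean of $p^{5b^2r}$ is bounded. This proves \eqref{unif}.
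\end{proof}

\noindent\underline{Application:}\\
Let $\mathfrak F$ be the standard fundamental domain of $\Gamma_1$, with hyperbolic measure $d\tau$. Let $\sigma_\tau\in G_1(\R)$ be the standard upper triangular element above $\tau$. Put $v=\operatorname{Im}\tau$ and $\g(\tau)=v^{\kappa/2}g(\tau)$, scaled so that $\int_{\mathfrak F}|\g|^2d\tau=1$. As a function on $G_a(\R)$ the Miyawaki lift is
$$\F(x)=\int_{\mathfrak F}F(x\sigma_\tau)\,\overline{\g(\tau)}\,d\tau.$$
Theorem \ref{period} with $b=1$ and the reproducing property of $B$ give $\|\F\|^2=\frac{8\pi}{\kappa-1}\prod_p\mathcal L_p$. Here $\mathcal L_p$ is the integral over $\SL_2(\Q_p)$ of $\phi_p$ against the spherical function of $g$, and $\SL_2(\Z_p)$ has volume $1$. Ito \cite[Section 3]{It23} has shown that, in the unitary normalization,
$$\mathcal L_p=\frac{\zeta_p(2N)\,L_p(n+\frac12,\mathrm{st}(g)\times f)}{\zeta_p(N)\,L_p(n+\frac32,f)\,L_p(2n+1,f,\mathrm{Ad})}.$$
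By Deligne's bound we conclude
\begin{equation}\label{norm}
\|\F\|^2\asymp\kappa^{-1}.
\end{equation}
In particular $\F\ne0$.

\section{The mass of Miyawaki lifts of large degree}
After passing to a subsequence, $\mu_\F$ converges vaguely to a measure $\mu$ of mass at most $1$. Let $\chi\ge0$ be a smooth, compactly supported, bi-$U(a)$-invariant function on $G_a(\R)$ with integral $1$. Put
$$\Phi_\kappa(x)=\|\F\|^{-2}\int|\F(xh)|^2\chi(h)\,dh.$$
These functions converge pointwise to the corresponding smoothing $\Phi$ of $\mu$. It is a nonnegative function of uniform moderate growth on $\Gamma_a\backslash G_a(\R)/U(a)$. The Theorem is equivalent to the assertion that $\Phi=1$ for every $\chi$.

We begin with the periods of $\Phi_\kappa$. Write $W_a=W_m\oplus W_s$.

\begin{lemma}\label{asym}
Let $s\le7j$. For every $x_0\in G_a(\R)$ we have $\int_{[G_m]}\Phi_\kappa(xx_0)\,dx\to1$. Further, let $\mathbf y$ act by $\diag(y,y^{-1})$, $y\ge1$, on one coordinate plane of $W_s$. For $\omega$ in a compact set,
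$$\int_{[G_m]}|\F(x\mathbf y\omega)|^2dx\ll y^{4s}\|\F\|^2.$$
\end{lemma}
\begin{proof}
Apply Theorem \ref{period} with $W_b=W_s\oplus W_1$. We get $\int_{[G_m]}|\F(xx_0)|^2dx=\sum_\alpha\phi(\alpha)Q_\alpha$, summed over the double cosets $\alpha$ of $\Gamma_b$, where
$$Q_\alpha=\sum_{\gamma\in\alpha}\int_{\mathfrak F}\int_{\mathfrak F}\overline{\g(\tau)}\g(\tau')\,B(\sigma_{\tau'}^{-1}x_0^{-1}\gamma x_0\sigma_\tau)\,d\tau\,d\tau'.$$
Put $\mathbf v=\int\overline{\g(\tau)}R(x_0\sigma_\tau)F\,d\tau$ and $\mathcal P(h)=\sum_{\gamma\in\Gamma_b}\langle R(\gamma_\infty)\mathbf v,R(h)F\rangle$. By Schur orthogonality, $Q_\alpha$ is the formal degree times $\langle T_\alpha\mathcal P,\mathcal P\rangle$, where $T_\alpha$ is the Hecke operator on $L^2(\Gamma_b\backslash G(\R))$. Hence $|Q_\alpha|\le\deg\alpha\cdot Q_1$. By \eqref{mac}, $\sum|\phi(\alpha)|\deg\alpha$ converges uniformly in $f$.

The terms with $\gamma\in G_1(\Q)$ add up to $\|\F\|^2$. In view of \eqref{norm} it suffices to prove two statements:
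\begin{enumerate}
\item[(i)] $Q_1\ll y^{4s}/\kappa$ for $x_0=\mathbf y\omega$;
\item[(ii)] for fixed $\alpha$, the terms of $Q_\alpha$ with $\gamma\notin G_1(\Q)$ give $o(1/\kappa)$ on average over $x_0$ in a compact set.
\end{enumerate}

Let $A_\gamma$ be the antilinear part, for the standard complex structure, of the restriction of $\sigma_\tau^{-1}x_0^{-1}\gamma^{-1}x_0$ to $W_a(\R)$. It does not involve $\tau'$, and $|B|\le(1+\|A_\gamma\|^2)^{-\kappa/2}$. The determinant in the Bergman kernel is linear in $\bar\tau'$. So as a function of $\tau'$, $|B|$ is a multiple of $\cosh(\operatorname{dist}(\tau',\tau_0)/2)^{-\kappa}$ for some $\tau_0$. Its integral over $\H_1$ is $8\pi/(\kappa-2)$ times its maximum. Now use $2|\g(\tau)\g(\tau')|\le|\g(\tau)|^2+|\g(\tau')|^2$ and unfold. For $\Sigma=\alpha$ or $\Sigma=\alpha\setminus G_1(\Q)$, the terms with $\gamma\in\Sigma$ contribute
\begin{equation}\label{schur}
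\ll\frac1\kappa\int_{\mathfrak F}|\g(\tau)|^2K_\Sigma\,d\tau,\qquad K_\Sigma=\sum_{\gamma\in\Gamma_1\backslash\Sigma}(1+\|A_\gamma\|^2)^{-\kappa/2}.
\end{equation}

We count the cosets with $\|A_\gamma\|\le r$ for $x_0=\mathbf y\omega$. Up to $O_\alpha(1)$ choices a coset is determined by $\gamma^{-1}|_{W_s}$. This map consists of an endomorphism of $W_s$ and two linear forms $\lambda,\lambda'$ on $W_s$, all with bounded denominators. The element $\sigma_\tau^{-1}$ scales $\lambda$ by $v^{-1/2}$ and $\lambda'$ by $v^{1/2}$. A symplectic embedding whose antilinear part has norm at most $r$ has norm at most $1+2r$. This leaves $\ll(1+r)^{6s^2}y^{4s-1}$ choices for the endomorphism and $\lambda'$. Two maps with these data in common differ by a map of real rank one, whose antilinear part has half its norm. This leaves $\ll y(1+r\sqrt v)^{2s}$ choices for $\lambda$. Summing over $r$ gives
$$K_\Sigma\ll_\alpha y^{4s}(1+v/\kappa)^s.$$
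Each term of the Fourier series of $\g$ decays exponentially for $v\ge\kappa$. Hence for $V\le\kappa$ we have $\int_{v>V}|\g|^2(1+v/\kappa)^sd\tau\ll\int_{v>V}|\g|^2d\tau$. This proves (i). By the mass equidistribution of $g$ \cite{HS10}, the last integral tends to $O(1/V)$. So in (ii) we may restrict $\tau$ to a compact set.

Fix $\tau$, and suppose that $A_\gamma=0$ for all $x_0$. Then $\gamma^{-1}|_{W_a}$ is complex linear for every compatible complex structure on $W_a(\R)$, the one on $W_1(\R)$ being fixed. Its $W_1$-component must vanish and its $W_a$-component must be a scalar. The scalar is $1$ because $\gamma$ fixes $W_m$, so $\gamma\in G_1(\Q)$. For all other $\gamma$ we have $A_\gamma\ne0$ for almost all $x_0$, by analyticity. Thus the $x_0$-average of $K_{\alpha\setminus G_1(\Q)}$ decreases to $0$ as $\kappa\to\infty$. By Dini's theorem the convergence is uniform in $\tau$ on compact sets. This proves (ii).
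\end{proof}

For $J\ge0$ let $U_J\subset G_a$ be the unipotent radical of the stabilizer of $\langle e_1,\dots,e_J\rangle$. Modulo its center it is $W_{a-J}^J$. A tuple $\xi=(\xi_1,\dots,\xi_J)\in W_{a-J}(\Z)^J$ defines the character $\psi_\xi(w_1,\dots,w_J)=\e(\sum\langle w_i,\xi_i\rangle)$. Put
$$\Phi_\xi(x)=\int_{U_J(\Z)\backslash U_J(\R)}\Phi(ux)\overline{\psi_\xi(u)}\,du.$$

\begin{lemma}\label{mean}
Let $J\le2j$, $W_{a-J}=W_J\oplus W_m$ and $\xi\in W_J(\Z)^J$. For every $x_0$, the integral $\int_{[G_m]}\Phi_\xi(xx_0)\,dx$ converges absolutely. It equals $1$ if $\xi=0$, and $0$ otherwise.
\end{lemma}
\begin{proof}
For the moment let $G_m$ act on any $m$ coordinate planes of $W_{a-J}$. Write an element of a Siegel set of $G_m$ as $x=\diag(y_1,\dots,y_m)\,\omega$ with $y_1\ge\dots\ge y_m\ge1$ and $\omega$ bounded. The measure is $\ll\prod y_i^{-2(m+1-i)}dy_i/y_i$. Let $L=G_{m-e}\ltimes U_J$, where $G_{m-e}$ acts on the last $m-e$ planes. Let $\Phi'$ be formed with a kernel of larger support than $\chi$. Count the points of $L(\Z)$ in a conjugate of a unit ball of $L(\R)$. For $u\in U_J(\R)$ this gives
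\begin{equation}\label{maj}
\Phi(uxx_0)\ll\prod_{i>e}y_i^{2(m+1-i)}\prod_iy_i^J\int_{[L]}\Phi'\big(h\diag(y_1,\dots,y_e,1,\dots,1)\,\omega x_0\big)\,dh.
\end{equation}
The same holds for $\Phi_\kappa$, uniformly in $\kappa$.

First take $J=0$, $e=1$ and $a-m\le6j$. By the second part of Lemma \ref{asym}, \eqref{maj} is an integrable majorant for the $\Phi_\kappa(xx_0)$ on $[G_m]$. The first part now gives
\begin{equation}\label{one}
\int_{[G_m]}\Phi(xx_0)\,dx=1\qquad\text{for all $x_0$ and all $m\ge a-6j$.}
\end{equation}

Return to $m=a-2J$ and take $e=2j$. The mean over $U_J(\Z)\backslash U_J(\R)$ is the limit of the means over a F\o lner sequence of sets $\mathcal B\subset U_J(\R)$. By \eqref{one} for $\Phi'$ and Fatou's lemma, the integral in \eqref{maj} is at most $1$. As $mJ<2e(m-e)$, it follows that $\sup_u\Phi(uxx_0)$ is integrable over $[G_m]$. The group $G_m$ fixes $\psi_\xi$. By dominated convergence and \eqref{one},
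$$\int_{[G_m]}\Phi_\xi(xx_0)\,dx=\lim_{\mathcal B}\frac1{|\mathcal B|}\int_{\mathcal B}\overline{\psi_\xi(u)}\int_{[G_m]}\Phi(xux_0)\,dx\,du=\lim_{\mathcal B}\frac1{|\mathcal B|}\int_{\mathcal B}\overline{\psi_\xi}.\qedhere$$
\end{proof}

Next we treat the Fourier coefficients of large rank. About $\kappa^{j(j+1)/2}$ Fourier--Jacobi coefficients of $F$ with index of size $j$ are relevant. Their theta components depend only on the genus of the index, and there are only $\kappa^{O(j)}$ genera. This redundancy is large enough to survive the restriction to $\H_a\times\H_1$.

\begin{lemma}\label{sieve}
Let $\xi_1,\dots,\xi_j\in W_{a-j}(\Z)$ be linearly independent and pairwise orthogonal. Then $\Phi_\xi=0$.
\end{lemma}
\begin{proof}
Using $\Gamma_{a-j}$, move the $\xi_i$ into the standard Lagrangian. Then $\xi$ is an integral $j\times(a-j)$ matrix of rank $j$. Write
$$Y=\begin{pmatrix}1&V\\0&1\end{pmatrix}\begin{pmatrix}Y_1&0\\0&Y_2\end{pmatrix}\begin{pmatrix}1&0\\V^t&1\end{pmatrix}$$
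with $Y_1$ of size $j$. It suffices to show that
\begin{equation}\label{test}
\int|\F|^2\,\varphi(Y_1,Y_2)\,\e\big(\tfrac12\tr LX+\tr\xi^tV\big)\,dX\,dV\,dY_1\,dY_2=o(1/\kappa).
\end{equation}
Here $X$ and $V$ run modulo $1$, the function $\varphi$ is continuous with compact support, and $L=0_j\oplus L_2$ is even.

\emph{Truncation.} We have $\F=\sum_T\beta(T)w(T,Y)^{1/2}\e(\frac12\tr TX)$, where
$$\beta(T)=\sum_{r,t}c(\T)\int_{\mathfrak F}\overline{\g(\tau)}\,\e\big(\tfrac t2\operatorname{Re}\tau\big)\Big(\frac{w(\T,Y\oplus v)}{w(T,Y)}\Big)^{1/2}d\tau,\qquad\T=\begin{pmatrix}T&r\\r^t&t\end{pmatrix}.$$
The quotient depends only on $\det T$, $\det\T$, $t$ and $v$. It is a Gaussian density in $r$ times a Gamma density in $t-T^{-1}[r]$, and so it is $\ll v^{a/2+1}$.

Put $\Delta_0=\kappa^{j^2/8}$. Define $\beta^\flat$ and $\F^\flat$ by imposing
$$v\le\kappa^2,\qquad t\le\kappa^2,\qquad\det T\le\kappa^{2N},\qquad\Delta(\T)<\Delta_0.$$
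Then $\beta^\flat$ is $\GL_a(\Z)$-invariant. Since $T^{-1}[r]<t$, it is a sum of $\kappa^{O(N)}$ terms. By Lemma \ref{local} each term is $\ll\kappa^{O(N)}\Delta_0^{1/2}$.

Consider the integral of $|\F-\F^\flat|^2$ over the domain in \eqref{test}. The range $v>\kappa^2$ contributes an exponentially small amount. By \eqref{W} and scaling, so do the $\T$ for which the eigenvalues of $\T(Y\oplus v)$ are not all $\asymp\kappa$. The remaining omitted terms have $\Delta(\T)\ge\Delta_0$. Apply Parseval's identity in $X$ and Cauchy's inequality in $r,t,\tau$. The integral of $w(T,Y)$ over our set of $Y$ is $\ll\kappa^{-a(a+1)/2}$. Lemma \ref{rare} with $\Y=(1_a\oplus v)/\kappa$ gives the bound $\kappa^{O(N)}\Delta_0^{-\eta}$. Since $\eta j^2/N$ is large, this is $\ll\kappa^{-4}$. So we may replace $\F$ by $\F^\flat$ in \eqref{test}.

\emph{Unfolding.} Write $T=\left(\begin{smallmatrix}T_1&R\\R^t&T_2\end{smallmatrix}\right)$ and $S=T_2-T_1^{-1}[R]$. Let $\D=\Z^j/T_1\Z^j$, with the pairing given by $T_1^{-1}$, and let $\nu\in\D^{a-j}$ be the class of $R$. The density $w(T,Y)$ is the product of $w(T_1,Y_1)$, a Gaussian density in $R$ centered at $-T_1V$, and the density $w'(S,Y_2)$ of weight $\kappa-j/2$. Unfolding the integral in $V$, our expression becomes
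$$\int\varphi(Y_1,Y_2)\sum_{T_1}w(T_1,Y_1)\,\vartheta(T_1,Y_2)\,\widehat\Psi_{T_1}(\xi)\,dY_1\,dY_2.$$
Here $0<\vartheta\le1$ is a value of the Fourier transform of the Gaussian, $\widehat\Psi_{T_1}(\xi)$ is the mean over $\nu\in\D^{a-j}$ of $\e(-\tr\xi^tT_1^{-1}\nu)\Psi_{T_1}(\nu)$, and
$$\Psi_{T_1}(\nu)=\sum_S\beta^\flat(T)\overline{\beta^\flat(T+L)}\,\big(w'(S,Y_2)\,w'(S+L_2,Y_2)\big)^{1/2}.$$
By \eqref{W} we need only consider $T_1$ whose eigenvalues are $\asymp\kappa$. There are $\ll\kappa^{j(j+1)/2}$ of them, and the $Y_1$-integral of $w(T_1,Y_1)$ is $\ll\kappa^{-j(j+1)/2}$.

\emph{Summation over a genus.} Fix $Y_2$ and a genus of matrices $T_1$. Identify their groups $\D$ by means of local isometries. Write $r=(r_1,r_2)$ with $r_1\in\Z^j$. Let $\rho\in\D$ be the class of $r_1$, and call $\theta=(\rho,\,t-T_1^{-1}[r_1],\,t)$ the type of $(r_1,t)$. There are $\kappa^{O(j)}$ types, and for each $T_1$ a type arises from $\kappa^{O(j)}$ pairs $(r_1,t)$.

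The lattice $\T$ is obtained by gluing $T_1$ to its Schur complement in $\T$ along $(\nu,\rho)$. So the genus of $\T$ depends only on that complement, on $(\nu,\rho)$ and on the genus of $T_1$. It follows that the sum over $r_2$ in $\beta^\flat(T)$ is a function of $\theta,\nu,S$ which does not depend on $T_1$. Hence every $\Psi_{T_1}$ is a combination, with coefficients $\ll\kappa^{O(j)}$, of the same $\kappa^{O(j)}$ functions $\Psi_{\theta,\theta'}$ on $\D^{a-j}$. By \eqref{W} we have $\sum_Sw'(S,Y_2)\ll1$, and so $\Psi_{\theta,\theta'}\ll\kappa^{O(N)}\Delta_0$.

Let $\xi(T_1)\in\D^{a-j}$ be the class of $\xi$ under our identification. It determines $T_1^{-1}[\xi]$ modulo $1$. This matrix is $O(1/\kappa)$, so it is determined exactly. As $\xi$ has rank $j$, the class $\xi(T_1)$ determines $T_1$. The frequencies $\xi(T_1)$ are therefore distinct. Cauchy's inequality and Plancherel's formula on $\D^{a-j}$ give
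$$\sum_{T_1}\big|\widehat\Psi_{\theta,\theta'}(\xi(T_1))\big|\ll\kappa^{j(j+1)/4}\,\kappa^{O(N)}\Delta_0.$$
Summing over the types and the genera, we get the bound $\kappa^{O(N)-j^2/8}$ for the whole expression. This proves \eqref{test}.
\end{proof}

It remains to show that these facts force $\Phi=1$. Here the right invariance under $U(a)$ is essential.

\begin{lemma}\label{sl2}
Let $u$ be a smooth function of uniform moderate growth on $\Gamma'\backslash\H_1$, where $\Gamma'$ is commensurable with $\Gamma_1$. If the nonzero frequencies of $u$ at one cusp all have the same sign, then $u$ is constant.
\end{lemma}
\begin{proof}
After scaling, $u=\sum_ru_r(y)\e(rx)$. The form $\omega=\operatorname{Im}(\bar u\,du)$ has integral $2\pi\sum r|u_r(y)|^2$ over the closed horocycle at height $y$. Write $d\omega=\Omega\,dx\,dy/y^2$. The function $\Omega$ decays rapidly in every cusp, and it has mean zero by Stokes' theorem. Long closed horocycles equidistribute \cite{Sa81}, so $\int_0^1\Omega(x+iy)\,dx\to0$ as $y\to0$. Applying Stokes' theorem above height $y$ gives $y\sum|r||u_r(y)|^2\to0$. For fixed $t$ it follows that
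$$\int_0^1|u(x+ty+iy)-u(x+iy)|^2dx\ll|t|\,y\sum|r||u_r(y)|^2\to0.$$
The horocycles also equidistribute in $\Gamma'\backslash\SL_2(\R)$. So the lift of $u$ is right invariant under all $\mathbf n(t)$. These elements and $\SO(2)$ generate $\SL_2(\R)$.
\end{proof}

\begin{lemma}\label{rigid}
Let $\Psi$ be a smooth function of uniform moderate growth on $\Gamma_m\backslash G_m(\R)$. Assume that it is right invariant under a maximal compact subgroup $U(E)$ of $\Sp(E)$, for a symplectic subspace $E\subset W_m(\R)$ with $\dim E\ge22$. If all nonconstant abelian Fourier coefficients of $\Psi$ along the Heisenberg group $U_1\subset G_m$ vanish, then $\Psi$ is constant.
\end{lemma}
\begin{proof}
Say that a symmetric matrix $L$ occurs if the coefficient of $\Psi$ at $L$ along $\Sym_m$ is not identically zero. By assumption, $L_{11}=0$ forces the first row of $L$ to vanish. Using $\GL_m(\Z)$, every occurring $L$ is anisotropic over $\Q$ modulo its radical. By Meyer's theorem it is semidefinite if its rank is at least $5$.

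We first exclude ranks above $5$. Let $L_0$ be definite of size $5$, and let $\Psi^{L_0}$ be the coefficient along the upper left $\Sym_5$. It is left invariant under $\Gamma_{m-5}$. Fix $x_0\in G_m(\R)$. The space $E\cap x_0^{-1}W_{m-5}$ has codimension at most $10$ in $E$, so it contains a complex line $x_0^{-1}\Pi$.

Let $x\in G_{m-5}(\R)$ be such that the plane $x\Pi$ is rational. The function $h\mapsto\Psi^{L_0}(xhx_0)$ on $\SL(\Pi)$ is left invariant under an arithmetic lattice and right invariant under a maximal compact subgroup. A rational root group of $x\Pi$ is $\Gamma_{m-5}$-conjugate to that of $e_6$. Its frequencies are entries $L_{66}$ of semidefinite matrices containing $L_0$, so they have one sign. By Lemma \ref{sl2} the function is constant. Such $x$ are dense, so $x\mapsto\Psi^{L_0}(xx_0)$ is right $\SL(\Pi)$-invariant. By Moore's ergodicity theorem it is constant. Hence an occurring $L$ with upper left block $L_0$ has lower right block zero, and thus rank $5$. So all occurring $L$ have rank at most $5$.

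Suppose that the largest occurring rank is $r\ge1$, attained at $L_0\oplus0$ with $L_0$ nondegenerate of size $r$. Let $\D$ be the discriminant form of $L_0$. The theta components of $\Psi^{L_0}$ give a nonzero function on the metaplectic cover of $G_{m-r}(\R)$ with values in $\C[\D^{m-r}]$. It transforms under the integral group by the dual Weil representation. By maximality of $r$ only the Schur complement $0$ occurs, so the function is left invariant under $\Sym_{m-r}(\R)$. It is then invariant under the opposite unipotent group too, and hence constant. We obtain a nonzero invariant vector $z\in\C[\D^{m-r}]$.

Every tuple in the support of $z$ generates an isotropic subgroup of $\D$. Choose one whose subgroup $C$ is as large as possible. Since $C$ has at most $5<m-r$ generators, we may move the tuple by $\SL_{m-r}(\Z)$ to the form $(\nu,0)$. The function $z(\nu,\cdot)$ on $\D$ is nonzero, supported on $C$, and proportional to its Fourier transform. It is therefore $C^\perp$-periodic, and $C^\perp=C$. So $L_0$ has an even unimodular overlattice. An even unimodular lattice of rank at most $5$ is isotropic, which is a contradiction.

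Thus only $L=0$ occurs. Then $\Psi$ is left invariant under $\Sym_m(\R)$ and $\Gamma_m$, which generate $G_m(\R)$.
\end{proof}

\begin{proof}[Proof of the Theorem]
Let $J\le2j$ be maximal such that $\Phi_\xi\ne0$ for some linearly independent $\xi_1,\dots,\xi_J$. The value $J=0$ is admissible by \eqref{one}.

Suppose $J=2j$. Using $\GL_{2j}(\Z)$ we may assume that $\xi_1,\dots,\xi_j$ are pairwise orthogonal. The coefficient of $\Phi$ along $U_{2j}\cap U_j$ for $\psi_\xi$ is not zero. This group contains the center of $U_j$. So $\Phi_{\xi'}\ne0$ for some extension $\psi_{\xi'}$ of the character to $U_j$. These extensions satisfy $\xi'_i\in\xi_i+\langle e_{j+1},\dots,e_{2j}\rangle$. The $\xi_i'$ are again independent and pairwise orthogonal, contrary to Lemma \ref{sieve}. Hence $J<2j$.

Using $\Gamma_{a-J}$ we may assume that $W_{a-J}=W_J\oplus W_m$ with all $\xi_i\in W_J$. Choose $x_0$ with $\Phi_\xi(x_0)\ne0$, and put $\Psi(x)=\Phi_\xi(xx_0)$ for $x\in G_m(\R)$. Let $E$ be the largest subspace of $W_m(\R)$ stable under the complex structure defined by $x_0$. Then $\dim E\ge2a-8J\ge22$, and $\Psi$ is right $U(E)$-invariant.

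Suppose that $\Psi$ has a nonzero coefficient for some $0\ne\xi'\in W_{m-1}(\Z)$ along the Heisenberg group $U_1'\subset G_m$. Number the coordinates so that $U_1'$ belongs to $e_{J+1}$. Restrict the character of $U_JU_1'$ to its intersection with $U_{J+1}$, and expand along $U_{J+1}$ as before. This produces a nonzero coefficient of $\Phi$ for a tuple $(\xi_1,\dots,\xi_J,\xi'+w)$ with $w\in W_J$. That tuple is independent, contrary to the maximality of $J$.

By Lemma \ref{rigid}, $\Psi$ is a nonzero constant. By Lemma \ref{mean} this forces $J=0$, and the constant is $1$. So $\Phi=1$ for every $\chi$, and $\mu$ is the invariant probability measure. Every vague limit point is this probability measure. The convergence therefore holds along the whole sequence and for all bounded continuous functions.
\end{proof}

\noindent\underline{Application:}\\
The statement on zero divisors follows by the argument of Shiffman and Zelditch \cite{SZ99} and Rudnick \cite{Ru05}. Put $u_\kappa=\kappa^{-1}\log(|\F|^2/\|\F\|^2)$, where $|\F|$ is the invariant absolute value. Then $u_\kappa-\log\det Y$ is plurisubharmonic. By the mean value inequality $u_\kappa\le o(1)$ on compact sets. By the Theorem, the supremum of $u_\kappa$ on any ball is at least $-o(1)$. So every subsequence has a limit point in $L^1_{\rm loc}$, and Hartogs' lemma shows that the limit is $0$. The Poincar\'e--Lelong formula gives
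$$\frac1\kappa\,[\operatorname{div}\F_{f,g}]\longrightarrow-\frac i{2\pi}\,\partial\bar\partial\log\det Y.$$

\subsection{Final remarks}
The closest earlier work is \cite{JLS24}. There the Fourier coefficients of a Saito--Kurokawa lift are expressed by central $L$-values, and the resulting shifted sums are bounded under the Generalized Riemann Hypothesis. De Faveri and Shem-Tov \cite{dFS26} treat non-holomorphic lifts on hyperbolic $4$-manifolds. A Fourier coefficient of a Miyawaki lift is a long sum of coefficients of an Ikeda lift, and we never estimate it sharply. We accept losses of size $\kappa^{O(N)}$ and recover them in Lemma \ref{sieve}. This is one reason why the degree must be large. The compactness argument gives no rate of convergence.

The genus invariance of theta components is a form of the generalized Maass relations of Yamazaki \cite{Ya86} and Hayashida \cite{Ha11}. Heim \cite{He12} passed such relations through the Witt operator to obtain Hecke eigenvalues of Miyawaki lifts. In Lemma \ref{sieve} they are passed through it for indices of large size.

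Theorem \ref{period} is modelled on the inner product formula of Rallis \cite{Ra84}, although $F$ is not a theta kernel. Its shape agrees with Ito's reformulation \cite{It23} of Ikeda's period conjecture \cite[Conjecture 5.1]{Ik06}; see \cite{IKK23} for partial results on that conjecture. The arguments with Fourier coefficients of maximal rank go back to Howe \cite{Ho82} and Li \cite{Li92}. The passage between the groups $U_J$ is an instance of the root exchange of \cite{GRS11}.

\end{document}
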